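\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{assumptionP}{Assumption P}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\im}{{\rm i}}
\newcommand{\ep}{\varepsilon}
\newcommand{\bA}{\mathbf A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}

\begin{document}

\title{\bf The Bethe--Sommerfeld conjecture in planar strips}
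\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a Schr\"odinger operator $(D-\bA)^2+V$ in a straight planar strip has finitely many spectral gaps if $\bA$ and $V$ are smooth and periodic along the strip. The period, the width and the size of the coefficients are arbitrary. More precisely, at every large energy the number of Bloch waves is, to leading order, at least that of the free strip. The result covers periodic magnetic fields of any flux, with Dirichlet or Neumann boundary conditions. The proof combines a WKB construction and a splitting into almost invariant blocks with the determinant method of Diophantine geometry.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

In this paper we prove the Bethe--Sommerfeld conjecture for the operator
\begin{equation}\label{H}
H=(D-\bA)^2+V\ ,\qquad D=-\im\nabla\ ,
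\end{equation}
in the strip $S=\R\times(0,L)$, with Dirichlet boundary conditions. Here $\bA$ and $V$ are real, smooth and periodic in the direction of the strip. The spectrum of $H$ is a union of bands, and the conjecture says that only finitely many gaps separate them.

As far as we know, this had been proved only under restrictions on the ratio between the period and the width. Here the ratio is arbitrary. We also obtain more than the absence of gaps: at \emph{every} large energy, $H$ has asymptotically at least as many Bloch waves as the free Laplacian (Theorem \ref{main}).

\medskip
Let us explain what has to be excluded. Take the period equal to $2\pi$, put $\alpha=\pi/L$ and fix an energy $\rho^2$. In the free strip each transversal mode $m<\rho/\alpha$, or \emph{channel}, carries one wave moving to the right and one moving to the left. Their momenta are $\pm f_0(m)$, where
\begin{equation}\label{f0}
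f_0(u):=\sqrt{\rho^2-\alpha^2u^2}\ .
\end{equation}
A periodic perturbation can block two waves that move in opposite directions and have the same momentum modulo 1. A gap appears if all the channels are blocked at once. In the plane the transversal momentum is continuous, and one can vary it to destroy such coincidences. In a strip it is quantized, and excluding the coincidences for every large $\rho$ is an arithmetic problem.

We give two applications. The first is to a strip in a constant or periodic magnetic field, with no condition on the flux. The second is to Neumann boundary conditions.

\medskip
The proof resembles in outline the quantum version of Nekhoroshev's construction that Bambusi and Langella \cite{BL} developed to bound the growth of Sobolev norms. Their scheme has an analytic part, which removes the perturbation to any order away from resonances, and a geometric part, which splits the lattice of the actions into invariant blocks. It is designed for unbounded perturbations, such as the magnetic term in \eqref{H}. We work at fixed energy, and take from \cite{BL} the division into two parts and the cutoffs on the small divisors. The theorems of \cite{BL} do not cover domains with boundary.

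Our analytic part, a WKB construction, gives approximate Bloch waves in most channels. Their momenta $\pm f_\pm(m)$ are correct up to any prescribed power of $\rho$, and the $f_\pm$ are smooth functions of a real variable. The geometric part splits the lattice into three almost invariant blocks. On two of them the eigenvalues are monotone in the quasimomentum, and this controls all the resonant channels at once. The third contains at most one open channel and is governed by a Hill operator.

The main new ingredient is Theorem \ref{arith}. It says that only $O(\rho^{19/20})$ channels $m$ have a partner $m'$ such that $f_+(m)+f_-(m')$ is extremely close to an integer. The precision of the normal form allows us to place the corresponding integer points on a few algebraic surfaces. Each of these either cuts the graph of $f_+(u)+f_-(v)$ along curves, or is itself the graph of a sum of two functions. In the latter case we conclude by Hilbert's irreducibility theorem, using that $f_0'$ is not a rational function.

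\medskip
We end with some comments on earlier work. In the plane the conjecture was proved by Popov and Skriganov \cite{PoS} and by Dahlberg and Trubowitz \cite{DT}, and with a magnetic potential by Mohamed \cite{Moh}. For $\R^d$ and arbitrary lattices see Parnovski \cite{Par} and Parnovski and Sobolev \cite{PS}; the latter paper includes magnetic potentials. These works use a quasimomentum of full dimension. We refer to \cite{Kuc} for a survey, and to \cite{AGQ} for recent work on the Maxwell operator.

The closest results are those of Beeken \cite{Bee} and Borisov \cite{Bor} for strips, where the ratio between period and width is restricted. Borisov requires this ratio to be smaller than an explicit constant of order $10^{-1}$. On the other hand he allows any bounded periodic perturbation, while we need smooth coefficients. We do not treat curved boundaries or tubes of higher dimension.

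Expansions of nonresonant eigenvalues have a long history; see \cite{FKT,Kar,PS}, and \cite{BLM} for the normal form point of view. The use of auxiliary polynomials to count integer points is due to Bombieri and Pila \cite{BP}, and for surfaces to Pila \cite{Pil}. We construct them by the box principle, as in Wilkie \cite{Wil}. Lemma \ref{curves} is a variant of an argument of Jarn\'ik \cite{Jar}. Lemma \ref{hit} is deduced from a theorem of Heath-Brown \cite{HB}, as in Walkowiak \cite{Wal}.

\part{Statements}

\section{Main results}

\subsection{Periodic operators in a strip}

We write $(x,y)$ for the points of $S$. After a dilation, the period is $2\pi$.

\begin{assumptionP}
The functions $\bA=(A_1,A_2)\in C^\infty(\overline S;\R^2)$ and $V\in C^\infty(\overline S;\R)$ are $2\pi$-periodic in $x$.
\end{assumptionP}

Let $\Omega:=(\R/2\pi\Z)\times(0,L)$. For $k\in\R$ consider on $L^2(\Omega)$ the operator
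$$
H(k):=(D_x+k-A_1)^2+(D_y-A_2)^2+V\ ,
$$
with Dirichlet conditions at $y=0,L$. Its eigenvalues $E_1(k)\leq E_2(k)\leq\dots$ are continuous and $1$-periodic in $k$, and they tend to infinity uniformly. By Floquet theory, $\spec H=\bigcup_jE_j([0,1])$; see \cite{Kuc,RS}.

\begin{definition}
The \emph{number of Bloch waves} of energy $\lambda$ is
$$
\cM(\lambda):=\#\{(j,k)\ :\ j\geq1\,,\ k\in[0,1)\,,\ E_j(k)=\lambda\}\ .
$$
\end{definition}

Thus $\lambda\in\spec H$ if and only if $\cM(\lambda)>0$. For $\bA=0$ and $V=0$ one has $\cM(\lambda)=2L\sqrt\lambda/\pi+O(1)$.

\subsection{The statement}

\begin{theorem}\label{main}
Let $L>0$ and let Assumption P hold. Then
\begin{equation}\label{liminf}
\liminf_{\lambda\to+\infty}\frac{\cM(\lambda)}{\sqrt\lambda}\geq\frac{2L}{\pi}\ .
\end{equation}
In particular $\spec H$ contains a half-line and has finitely many gaps.
\end{theorem}

\begin{remark}
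The free case shows that the constant in \eqref{liminf} is optimal. No energy, period or width is excluded.
\end{remark}

\section{Applications}

\subsection{Application 1: strips in a magnetic field}

In the plane, a periodic magnetic field has a periodic vector potential only if its flux through a cell vanishes. In a strip there is no such obstruction.

\begin{corollary}\label{field}
Let $\mathsf B$ and $V$ be real, smooth on $\overline S$ and periodic in $x$ with a common period; for instance, $\mathsf B$ may be any constant. The Dirichlet Schr\"odinger operator with magnetic field $\mathsf B$ and potential $V$ has finitely many spectral gaps.
\end{corollary}

\subsection{Application 2: Neumann boundary conditions}

\begin{theorem}\label{neumann}
Theorem \ref{main} remains true for the boundary condition $(D_y-A_2)\psi=0$ at $y=0,L$.
\end{theorem}

Both results are proved in Section \ref{sec.app}.

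\part{Proofs}

\section{Analytic part}\label{sec.an}

Conjugation by $\exp(\im\int_0^yA_2\,dy')$ removes $A_2$, and a translation of $k$ removes the mean of $A_1$. Neither changes $\cM$. From now on
$$
\bA=(a,0)\ ,\qquad \int_\Omega a=0\ ,\qquad \alpha:=\pi/L\ ,\qquad \lambda=\rho^2\ .
$$
We fix $\eta\in(0,1/20)$, $\ep\in(0,1/100]$ and an integer $J\geq10$. The last two will be chosen in Section \ref{sec.geo}. Constants may depend on these parameters and on $L,a,V$, but not on $\rho$, which is always large. We write $X\simeq Y$ if $X/Y$ lies between two positive constants, and $O(\rho^{-\infty})$ for a quantity which is $O(\rho^{-p})$ for every $p$. The $n$-th \emph{row} is the space of the functions $e^{\im nx}g(y)$, and $\Pi_n$ is the orthogonal projector on it.

Let $\cD:=\{\xi\in\R^2:\ |\xi_1|,\ \xi_2\in[\eta\rho/2,2\rho]\}$. For $\xi\in\cD$ we put $t:=\xi_1/\xi_2$.

\begin{definition}
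The point $\xi$, or its slope $t$, is \emph{nonresonant} if
$$
|\sin(lLt)|\geq\rho^{-3\ep}\qquad\text{for all integers }1\leq l\leq\rho^\ep\ .
$$
\end{definition}

Note that $\sin(lLt)$ vanishes exactly when $\xi$ is orthogonal to $(l,\alpha p)$ for some $p\in\Z$.

\begin{theorem}[Normal form lemma]\label{nf}
There is a real function $e\in C^\infty(\cD)$ with
\begin{equation}\label{est.e}
|\partial^\beta e(\xi)|\leq C_\beta\,\rho^{10\ep-(1-4\ep)|\beta|}\qquad\forall\beta\ ,
\end{equation}
and with the following property. Let $\xi=(n+k,\alpha m)\in\cD$ be nonresonant, with $n,m\in\Z$ and $k\in[0,1)$. Then there is a normalized $\psi$ in the domain of $H(k)$, supported in the rows $n'$ with $|n'-n|\leq\rho^{6\ep}$, such that
\begin{equation}\label{quasi}
\|(H(k)-|\xi|^2-e(\xi))\psi\|\leq C\rho^{-J/2}\ .
\end{equation}
\end{theorem}

\subsection{Solution of the cohomological equation}

Because of the reflections at the boundary, we work with pairs $g=(g^+,g^-)$ of smooth functions of $(x,y,t)$. They are trigonometric polynomials in $x$, and their \emph{degree} is the degree in $x$. We put $\langle g\rangle:=\frac1{2|\Omega|}\int_\Omega(g^++g^-)$, and we say that $g$ has \emph{size} $M$ if
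$$
|\partial_t^p\partial_{x,y}^\beta g^\pm|\leq C_{p,\beta}\,M\rho^{\ep(4p+|\beta|)}\qquad\forall p,\beta\ .
$$

\begin{lemma}\label{cohom}
Let $g$ have size $M$, degree at most $\rho^\ep$ and $\langle g\rangle=0$. There is a pair $b=\cS g$, of size $M\rho^{4\ep}$ and of degree not larger than that of $g$, such that
$$
(t\partial_x\pm\partial_y)b^\pm=g^\pm\ .
$$
If $t$ is nonresonant, then $b^+=b^-$ at $y=0,L$. If $g$ is real, $b$ can be taken real.
\end{lemma}

\begin{proof}
Denote by $g_l^\pm(y)$ the Fourier coefficients in $x$, and set
$$
b_l^\pm(y):=e^{\mp\im lty}\big(c_l\pm I^\pm_l(y)\big)\ ,\qquad I_l^\pm(y):=\int_0^ye^{\pm\im lty'}g_l^\pm(y')\,dy'\ .
$$
The differential equations and the condition at $y=0$ hold for any $c_l$. The condition at $y=L$ reads
$$
2\im\sin(lLt)\,c_l=e^{-\im lLt}I_l^+(L)+e^{\im lLt}I_l^-(L)\ .
$$
For $l=0$ it follows from $\langle g\rangle=0$, and we take $c_0=0$. Let $\chi$ be a smooth cutoff supported in $[-1,1]$ and equal to 1 near 0. For $l\neq0$ define $c_l$ as the right-hand side multiplied by
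$$
\frac{1-\chi(\rho^{3\ep}\sin(lLt))}{2\im\sin(lLt)}\ .
$$
The $p$-th derivative of this factor is $O(\rho^{3\ep+4\ep p})$, and the sum over $l$ costs a further $\rho^\ep$. This gives the size of $b$. If $g$ is real, take the real part.
\end{proof}

\subsection{Proof of Theorem \ref{nf}}

Let $\tilde a,\tilde V$ be the truncations of $a,V$ to degree $\rho^\ep/(2J)$. The errors are $O(\rho^{-\infty})$ in every $C^p$ norm. Put $\tilde H:=(D_x-\tilde a)^2+D_y^2+\tilde V$.

We first remove the term of order one. The pair $\varphi:=\cS(t\tilde a,t\tilde a)$ is real and has size $\rho^{4\ep}$. With $\theta^\pm:=\xi_1x\pm\xi_2y+\varphi^\pm$ one has
\begin{gather*}
e^{-\im\theta^\pm}\tilde He^{\im\theta^\pm}=|\xi|^2-2\im\xi_2(t\partial_x\pm\partial_y)+\cL^\pm\ ,\\
\cL^\pm:=(D_x+\partial_x\varphi^\pm-\tilde a)^2+(D_y+\partial_y\varphi^\pm)^2+\tilde V\ .
\end{gather*}
The operator $\cL=(\cL^+,\cL^-)$ multiplies sizes by $\rho^{10\ep}$ and raises degrees by at most $\rho^\ep/J$. Starting from $b_0:=(1,1)$, define for $0\leq j<J$
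\begin{equation}\label{rec}
g_j:=\cL b_j-\sum_{i<j}e_ib_{j-i}\ ,\qquad e_j:=\langle g_j\rangle\ ,\qquad b_{j+1}:=\frac1{2\im}\cS(g_j-e_jb_0)\ .
\end{equation}
By induction, $b_j$ has size $\rho^{14\ep j}$ and degree at most $j\rho^\ep/J$, and $e_j$ has size $\rho^{14\ep j+10\ep}$. Set
$$
b:=\sum_{j\leq J}\xi_2^{-j}b_j\ ,\qquad \hat e:=\sum_{j<J}\xi_2^{-j}e_j\ ,\qquad v:=e^{\im\theta^+}b^+-e^{\im\theta^-}b^-\ .
$$
Then $e:=\operatorname{Re}\hat e$ satisfies \eqref{est.e}. By \eqref{rec}, all the terms with a factor $\xi_2^{-j}$, $j<J$, cancel in $(\tilde H-|\xi|^2-\hat e)v$. This function is therefore $O(\rho^{-J(1-14\ep)+10\ep})$, hence $O(\rho^{-J/2})$.

Now let $\xi=(n+k,\alpha m)$ be nonresonant. At $y=0,L$ we have $e^{\im\xi_2y}=e^{-\im\xi_2y}$, $\varphi^+=\varphi^-$ and $b^+=b^-$. So $e^{-\im kx}v$ belongs to the domain of $H(k)$. Moreover
$$
|v|^2=2-2\cos(2\xi_2y+\varphi^+-\varphi^-)+o(1)\ ,
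$$
and an integration by parts in $y$ gives $\|v\|^2=2|\Omega|+o(1)$. Next, $\partial_x^p\partial_y^{p'}(e^{-\im\xi_1x}v)=O(\rho^{5\ep p+p'})$. Hence the part of $e^{-\im kx}v$ in the rows $|n'-n|>\rho^{6\ep}$ is $O(\rho^{-\infty})$ in $H^2(\Omega)$. Discarding it and normalizing, we get \eqref{quasi} with $\hat e$ in place of $e$. Since $H(k)$ is self-adjoint, passing to the real part of $\hat e$ does not increase the left-hand side. \qed

\subsection{The regular channels}

Let $\cI:=[\eta\rho/\alpha,(1-\eta)\rho/\alpha]$, and recall \eqref{f0}.

\begin{lemma}\label{lem.f}
There are real functions $f_\pm\in C^\infty(\cI)$ such that $\xi=(\pm f_\pm(u),\alpha u)$ belongs to $\cD$ and solves $|\xi|^2+e(\xi)=\lambda$. They satisfy
\begin{equation}\label{est.f}
|(f_\pm-f_0)^{(j)}|\leq C_j\,\rho^{-(1-4\ep)j}\qquad\forall j\geq0\ .
\end{equation}
In particular $f_\pm\simeq\rho$, $-f_\pm'\simeq1$ and $-f_\pm''\simeq\rho^{-1}$.
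\end{lemma}

\begin{proof}
Write $f_\pm=f_0+w$ and $u=\rho^{1-4\ep}s$. The equation becomes
$$
2\rho^{-1}f_0\,w+\rho^{-1}w^2+\rho^{-1}e(\pm(f_0+w),\alpha u)=0\ .
$$
We have $\rho^{-1}f_0\geq\sqrt\eta$, and the derivatives of $\rho^{-1}f_0$ in $s$ are bounded. For $|w|\leq1$ the other two terms are $o(1)$, together with all their derivatives in $(s,w)$, by \eqref{est.e}. The implicit function theorem gives a solution $w(s)$ whose derivatives of every order are bounded.
\end{proof}

For $m\in\cI\cap\Z$ we write $\pm f_\pm(m)=n_m^\pm+k_m^\pm$, with $n_m^\pm\in\Z$ and $k^\pm_m\in[0,1)$.

\begin{definition}
The channel $m\in\cI\cap\Z$ is \emph{$\pm$-regular} if $(\pm f_\pm(m),\alpha m)$ is nonresonant and
\begin{equation}\label{sep}
\dist(f_\pm(m)-f_\pm(m'),\Z)>\rho^{-2}\qquad\forall m'\in\cI\cap\Z\ ,\quad 0<|m-m'|\leq\rho^{7\ep}\ .
\end{equation}
\end{definition}

\begin{lemma}\label{equi}
Uniformly in the interval $I\subset[0,1)$, the number of $\pm$-regular channels with $k_m^\pm\in I$ is $(1-2\eta)|I|\rho/\alpha+o(\rho)$.
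\end{lemma}

\begin{proof}
Write $f=f_\pm$. Since $-f''\simeq\rho^{-1}$, van der Corput's second derivative test gives $\sum_me^{2\pi\im pf(m)}=O_p(\rho^{1/2})$ for every integer $p\neq0$. By the Erd\H os--Tur\'an inequality the statement holds if all $m\in\cI\cap\Z$ are counted (see \cite{KN} for both results). It remains to show that only $o(\rho)$ channels are not regular.

The slope $f(u)/(\alpha u)$ is bounded and monotone, with derivative of size $\rho^{-1}$. For fixed $l$, the inequality $|\sin(lLt)|<\rho^{-3\ep}$ thus holds on $O(l)$ intervals of $u$ of length $O(\rho^{1-3\ep}/l)$. So $O(\rho^{1-2\ep})$ channels are resonant.

For fixed $h=m'-m$, the function $f(u+h)-f(u)$ is monotone, with derivative of size $|h|/\rho$ and values $O(|h|)$. It is within $\rho^{-2}$ of an integer for $O(|h|)$ integers $u$. So \eqref{sep} fails for $O(\rho^{14\ep})$ channels.
\end{proof}

\section{Geometric part and conclusion of the proof}\label{sec.geo}

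The following arithmetic estimate fixes our remaining parameters. It is proved in Section \ref{sec.ar}.

\begin{theorem}\label{arith}
There are absolute constants $\kappa\in(0,1/100]$ and $q\in\mathbb N$, $q\geq10$, with the following property. Let $\alpha>0$, let $\cI_0\subset(-1/\alpha,1/\alpha)$ be a compact interval, and let the real functions $f_1,f_2\in C^\infty(\rho\cI_0)$ satisfy
\begin{equation}\label{hyp}
|(f_i-f_0)^{(j)}|\leq C_j\,\rho^{-(1-\kappa)j}\qquad\forall j\geq0\ .
\end{equation}
Then there are $O(\rho^{19/20})$ integers $m\in\rho\cI_0$ for which one can find integers $m'\in\rho\cI_0$ and $n$ with
\begin{equation}\label{coinc}
|f_1(m)+f_2(m')-n|\leq\rho^{-q}\ .
\end{equation}
The implied constant depends only on $\alpha$, $\cI_0$ and the $C_j$.
\end{theorem}

From now on
$$
\ep:=\kappa/4\ ,\qquad J:=4q+10\ ,\qquad\delta:=\rho^{-q-2}\ .
$$

\subsection{The invariant partition: definitions and statement}

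Write $H(k)=(D_x+k)^2+D_y^2+W(k)$, where
$$
W(k):=-a(D_x+k)-(D_x+k)a+a^2+V\ .
$$
For $k\in[-1,2]$, the smoothness of $a$ and $V$ gives
\begin{equation}\label{rows}
\|\Pi_nW(k)\Pi_{n'}\|\leq C_p\,\langle n\rangle\langle n-n'\rangle^{-p}\qquad\forall p\ .
\end{equation}

Let $m_*\geq1$ minimize $|\lambda-\alpha^2m^2|$, and put $\mu:=\lambda-\alpha^2m_*^2$. Then
\begin{equation}\label{others}
|\lambda-\alpha^2m^2|\geq c\rho\qquad\forall m\geq1\ ,\quad m\neq m_*\ .
\end{equation}
One of the integers $\lfloor\rho^{1/8}\rfloor$, $\lfloor\rho^{1/4}\rfloor$, which we call $R$, satisfies $|\mu|^{1/2}\notin[R/4,4R]$. Together with \eqref{others} this gives
\begin{equation}\label{barrier}
|(n+k)^2+\alpha^2m^2-E|\geq cR^2\qquad\text{if }\ R/2\leq|n|\leq2R\ ,\quad|E-\lambda|\leq1\ ,
\end{equation}
for all $m\geq1$ and $k\in[-1,2]$. We split the rows into three blocks:
$$
X_+:=\{n>R\}\ ,\qquad X_0:=\{|n|\leq R\}\ ,\qquad X_-:=\{n<-R\}\ .
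$$

For $X\subset\Z$, let $\Pi_X:=\sum_{n\in X}\Pi_n$ and let $H_X(k)$ be the compression of $H(k)$ to the range of $\Pi_X$. Denote by $N_X(E,k)$ the number of its eigenvalues not exceeding $E$. We abbreviate
$$
N(k):=N_\Z(\lambda,k)\ ,\qquad N_\pm(k):=N_{X_\pm}(\lambda,k)\ .
$$

\begin{theorem}\label{partition}
For large $\rho$ the following holds.
\begin{itemize}
\item[(1)] On $[0,1]$, $N_+$ is nonincreasing and $N_-$ is nondecreasing. Each varies by at most $\rho/\alpha+C$ on $[\delta,1-\delta]$.
\item[(2)] There is a union $\cK\subset[\eta,1-\eta]$ of at most three closed intervals, with $|\cK|\geq1-6\eta$, such that for $k\in\cK$
\begin{equation}\label{sandwich}
N_+(k+\delta)+N_-(k-\delta)\leq N(k)-N_0\leq N_+(k-\delta)+N_-(k+\delta)\ ,
\end{equation}
where $N_0$ is constant on each of the intervals.
\end{itemize}
\end{theorem}

\subsection{Proof of Theorem \ref{partition}}

We first show that, near the energy $\lambda$, the blocks are invariant up to a negligible error.

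\begin{lemma}\label{decouple}
For every $X\subset\Z$ and $k\in[-1,2]$,
\begin{equation}\label{dec}
\sum_{\sigma\in\{+,0,-\}}N_{X\cap X_\sigma}(\lambda-\delta,k)\leq N_X(\lambda,k)\leq\sum_{\sigma\in\{+,0,-\}}N_{X\cap X_\sigma}(\lambda+\delta,k)\ .
\end{equation}
If $\psi$ is a normalized eigenvector of $H_{X_0}(k)$ with eigenvalue $E$ and $|E-\lambda|\leq1$, then $\|(H(k)-E)\psi\|=O(\rho^{-\infty})$.
\end{lemma}

\begin{proof}
Let $Y:=H_X(k)-\bigoplus_\sigma H_{X\cap X_\sigma}(k)$. It connects only rows in different blocks, and for such rows $|n|\leq R+1+|n-n'|$. By \eqref{rows} and Schur's test, $\|Y\|\leq CR$, and $Y$ is $O(\rho^{-\infty})$ on vectors supported in the rows with $\big||n|-R\big|>R/4$.

Let $s\in[0,1]$, and let $\psi$ be a normalized eigenvector of $H_X(k)-sY$ whose eigenvalue is within 1 of $\lambda$. Fix $p\geq1$ and put
$$
Z_j:=\Big\{n:\ \big||n|-R\big|\leq\frac R2-\frac{jR}{4p}\Big\}\ ,\qquad j=0,\dots,p\ .
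$$
Project the eigenvalue equation on the rows $Z_{j+1}$. By \eqref{barrier} and \eqref{rows},
$$
\|\Pi_{Z_{j+1}}\psi\|\leq CR^{-1}\|\Pi_{Z_j}\psi\|+O(\rho^{-\infty})\ .
$$
Hence $\|\Pi_{Z_p}\psi\|=O(R^{-p})$. The set $Z_p$ does not depend on $p$, so $\|Y\psi\|=O(\rho^{-\infty})$. Taking $X=\Z$ and $s=1$ gives the last claim.

The ordered eigenvalues of $H_X(k)-sY$ are continuous and piecewise analytic in $s$, with derivative $-\langle Y\psi,\psi\rangle$ for a suitable eigenvector $\psi$. They therefore move with speed $O(\rho^{-\infty})$ while they are within 1 of $\lambda$. This proves \eqref{dec}.
\end{proof}

\begin{lemma}\label{center}
There is $c_0>0$ such that, for large $\rho$, there is a set $\cK$ of the form described in Theorem \ref{partition} with
$$
\dist(\lambda,\spec H_{X_0}(k))\geq c_0\qquad\forall k\in\cK\ .
$$
\end{lemma}

\begin{proof}
Denote by a bar the average in $y$, and put $U:=\overline{a^2}-\bar a^2+\bar V$. Consider on the circle the operator
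$$
h(k):=(D_x+k-\bar a)^2+U\ .
$$
Since $\bar a$ has zero mean, $h(k)$ is unitarily equivalent to $(D_x+k)^2+U$. Thus $E\in\spec h(k)$ if and only if $\Delta(E)=2\cos2\pi k$, where $\Delta$ is the Hill discriminant of $U$ \cite[Sect.~XIII.16]{RS}.

We claim that for some $c_0\in(0,1]$
\begin{equation}\label{hill}
\dist(\spec h(k),\spec h(k'))\geq4c_0\qquad\text{if }k,k'\in[0,\tfrac12]\ ,\quad|k-k'|\geq\eta\ .
\end{equation}
On bounded sets of energies this follows from the continuity of $\Delta$. At high energy it holds because $\spec h(k)$ lies within $\|U\|_\infty$ of $\{(n+k)^2:n\in\Z\}$.

By \eqref{hill}, the points $k\in[0,\frac12]$ with $\dist(\mu,\spec h(k))<2c_0$ form a set of diameter at most $\eta$. Also $\spec h(1-k)=\spec h(k)$. Removing two open intervals of length $2\eta$ from $[\eta,1-\eta]$, we obtain a set $\cK$ on which $\dist(\mu,\spec h(k))\geq2c_0$.

Suppose that $k\in\cK$ and that $H_{X_0}(k)$ has a normalized eigenvector $\psi$ with eigenvalue $E$, $|E-\lambda|<c_0$. Let $\phi:=\sqrt{2/L}\sin(\alpha m_*y)$, and write $\psi=w(x)\phi(y)+\psi'$ with $\psi'(x,\cdot)\perp\phi$. On the rows $X_0$ the operator $W(k)$ has norm $O(R)$, and $R^2\leq\rho^{1/2}$. So \eqref{others} gives $\|\psi'\|=O(R/\rho)$.

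Now project $(H(k)-E)\psi=O(\rho^{-\infty})$ on $\phi$. We have $\int g\phi^2dy=\bar g+O(\rho^{-1})$ for $g=a,\partial_xa,a^2,V$. Therefore
$$
\|(h(k)+\alpha^2m_*^2-E)w\|=O(R^2/\rho)=o(1)\ ,\qquad\|w\|=1-o(1)\ .
$$
It follows that $\dist(\mu,\spec h(k))\leq c_0+o(1)$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{partition}]
For $k<k'$ in $[-1,2]$ one has
$$
H(k')-H(k)=(k'-k)(2D_x-2a+k+k')\ .
$$
The compression of the last factor is at least $1$ on $X_+$ and at most $-1$ on $X_-$. By the min-max principle, $N_+$ and $N_-$ are monotone as stated, and
\begin{equation}\label{speed}
N_\pm(k\pm\delta)\leq N_{X_\pm}(\lambda-\delta,k)\leq N_{X_\pm}(\lambda+\delta,k)\leq N_\pm(k\mp\delta)\ .
\end{equation}
By Lemma \ref{center}, $N_{X_0}(\lambda\pm\delta,k)$ equals a constant $N_0$ on each interval of $\cK$. So \eqref{dec} with $X=\Z$ and \eqref{speed} give (2).

Multiplication by $e^{\im x}$ conjugates $H_{X_-}(1)$ to $H_X(0)$, where $X=X_-\cup\{-R\}$. On the single row $-R$ one has $H_{\{-R\}}(0)\geq R^2-CR+D_y^2\geq D_y^2$. This row thus has at most $\rho/\alpha+C$ eigenvalues not exceeding $\lambda+\delta$. By \eqref{dec} and \eqref{speed},
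$$
N_-(1)\leq N_-(\delta)+\rho/\alpha+C\ .
$$
In the same way $H_{X_+}(0)$ is conjugate to $H_{X_+\cup\{R\}}(1)$, and $N_+(0)\leq N_+(1-\delta)+\rho/\alpha+C$. This proves (1).
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{main}}

The next lemma shows that each regular channel produces a jump of $N_\pm$, and that these jumps add up when they are close to each other.

\begin{lemma}\label{jumps}
Let $[k_1,k_2]\subset[0,1]$ have length at most $\rho^{-q}$. Suppose that $r$ of the $\pm$-regular channels have $k_m^\pm\in[k_1+\delta,k_2-\delta]$. Then $|N_\pm(k_2)-N_\pm(k_1)|\geq r$.
\end{lemma}

\begin{proof}
We treat the sign $+$ and omit it from $k_m^+,n_m^+$; for the other sign, replace $k$ by $-k$. The family
$$
\mathcal P(k):=H_{X_+}(k)-\lambda+(k-k_1)(k_2-k)
$$
is affine in $k$, and equals $H_{X_+}(k)-\lambda$ at $k_1$ and $k_2$. Its derivative is
$$
B:=\Pi_{X_+}(2D_x-2a+k_1+k_2)\Pi_{X_+}\geq1\ .
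$$
Give the form domain of $B$ the scalar product $\langle B\cdot,\cdot\rangle$. In this Hilbert space the quadratic form of $\mathcal P(0)$ is closed and bounded below, and its domain is compactly embedded. Hence $\mathcal P(k)=B(k-T)$, with $T$ self-adjoint in that space and with discrete spectrum. Counting the nonpositive directions of the forms, we see that $N_+(k_1)-N_+(k_2)$ is the number of eigenvalues of $T$ in $[k_1,k_2)$.

For each of the $r$ channels, Theorem \ref{nf} and Lemma \ref{lem.f} give a normalized vector $\psi_m$, supported in the rows $X_+$, with $\|\mathcal P(k_m)\psi_m\|\leq2\rho^{-2q}$. Since $B\geq1$,
$$
\|(T-k_m)\psi_m\|_B\leq2\rho^{-2q}\|\psi_m\|_B\ .
$$
So the spectral projection of $T$ on $(k_1,k_2)$ changes $\psi_m$ by a relative error of at most $2\rho^{-2q}/\delta=2\rho^{2-q}$.

By \eqref{sep}, two distinct channels among these satisfy $|m-m'|>\rho^{7\ep}$, and hence $|n_m-n_{m'}|\geq c\rho^{7\ep}$. The rows supporting $\psi_m$ and $\psi_{m'}$ are then at distance at least $\rho^{6\ep}$, so that $\langle B\psi_m,\psi_{m'}\rangle=O(\rho^{-\infty})$. Normalize the $\psi_m$ in $\|\cdot\|_B$ and project them. Their Gram matrix differs from the identity by entries $O(\rho^{2-q})$, and $r=O(\rho)$. They are therefore linearly independent.
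\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For each sign, mark the points $k_m^\pm$ of the $\pm$-regular channels, with multiplicity. Surround each marked point by an open interval of radius $3\delta$. The connected components of the union have length $O(\rho\delta)$, hence at most $\rho^{-q}$.

Let $\cF_\pm$ be the family of the components that are contained in $\cK$ and contain only points of sign $\pm$. For a component $I=(k_1,k_2)\subset\cK$, let $r(I)$ be the number of its marked points, and put $\nu_\pm(I):=|N_\pm(k_2)-N_\pm(k_1)|$.

If a component contains both $k^+_m$ and $k^-_{m'}$, then $\dist(f_+(m)+f_-(m'),\Z)\leq\rho^{-q}$. By \eqref{est.f}, Theorem \ref{arith} applies to $(f_+,f_-)$ and to $(f_-,f_+)$. So such components contain $O(\rho^{19/20})$ marked points in total. Lemma \ref{equi} and $|\cK|\geq1-6\eta$ then give
\begin{equation}\label{many}
\sum_{I\in\cF_\pm}r(I)\geq(1-8\eta)\frac\rho\alpha-o(\rho)\ .
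\end{equation}
By Lemma \ref{jumps}, $\nu_-(I)\geq r(I)$ for $I\in\cF_-$. Thus the components of $\cF_-$ account for almost all the variation of $N_-$ allowed by Theorem \ref{partition}(1), and
\begin{equation}\label{few}
\sum_{I\in\cF_+}\nu_-(I)\leq\frac\rho\alpha+C-\sum_{I\in\cF_-}r(I)\leq8\eta\frac\rho\alpha+o(\rho)\ .
\end{equation}

Let $I=(k_1,k_2)\in\cF_+$. Apply \eqref{sandwich} at $k_1+\delta$ and at $k_2-\delta$, and then Lemma \ref{jumps} to $[k_1+2\delta,k_2-2\delta]$. We get
$$
N(k_1+\delta)-N(k_2-\delta)\geq N_+(k_1+2\delta)-N_+(k_2-2\delta)-\nu_-(I)\geq r(I)-\nu_-(I)\ .
$$
By continuity, at least $r(I)-\nu_-(I)$ of the functions $E_j$ take the value $\lambda$ in $I$. By \eqref{many} and \eqref{few}, the components of $\cF_+$ contribute at least $(1-16\eta)\rho/\alpha-o(\rho)$ to $\cM(\lambda)$. Exchanging the signs, the same holds for $\cF_-$. The two families are disjoint, so
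$$
\liminf_{\lambda\to+\infty}\lambda^{-1/2}\cM(\lambda)\geq\frac{2(1-16\eta)}\alpha\ .
$$
Letting $\eta\to0$ gives \eqref{liminf}. Hence $\spec H$ contains a half-line. Only finitely many bands meet its complement, so the gaps are finitely many.
\end{proof}

\section{Proof of Theorem \ref{arith}}\label{sec.ar}

\begin{remark}
Curvature alone does not give the theorem. Take a prime $\rho\equiv1$ mod 4 and the parabola $f(u)=-u^2/\rho$. Then for every integer $m$ there is $m'\in[0,\rho)$ with $f(m)+f(m')\in\Z$. The shape of $f_0$ will be used in Subsection \ref{sec.sum}.
\end{remark}

We fix
$$
d:=12000\ ,\qquad j_0:=4d^2+3\ ,\qquad\kappa:=1/(2j_0)\ .
$$
The integer $q>\max\{2d,j_0\}$ is chosen in Subsection \ref{sec.flat}. A \emph{solution} is a triple of integers $(m,m',n)$ satisfying \eqref{coinc}, with $m,m'\in\rho\cI_0$. The \emph{height} of a polynomial is the largest modulus of its coefficients. By Gelfond's inequality \cite[Lemma 1.6.11]{BG}, a factor over $\Z$ of an integer polynomial of bounded degree has height at most a constant times the height of that polynomial.

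Divide $(\rho\cI_0)^2$ into $O(\rho^{1/5})$ boxes with sides at most $\rho^{9/10}$, and fix one of them. It suffices to prove that \emph{the solutions with $(m,m')$ in this box involve $O(\rho^{3/4})$ values of $m$}. By Lemma \ref{curves} we may discard the solutions for which $(m,m')$ is within $\rho^{-1}$ of an algebraic curve of bounded degree, and we may do so a bounded number of times.

Let $p(u,v)=p_1(u)+p_2(v)$ be the Taylor polynomial of $f_1(u)+f_2(v)$ at the center of the box, of degree $12(q+2)$. By \eqref{hyp} and $\kappa\leq1/100$, on the box we have
\begin{equation}\label{taylor}
|(f_i-p_i)^{(j)}|\leq\rho^{-q}\qquad(j\leq j_0)\ .
\end{equation}
Within distance 1 of the box we also have
\begin{equation}\label{est.p}
|\partial^\beta p|\leq C\rho^{1-(1-\kappa)|\beta|}\qquad\forall\beta\ .
\end{equation}
For a polynomial $Q(u,v,w)$ put $\Phi_Q(u,v):=Q(u,v,p(u,v))$. If $Q$ has degree at most $d$ and height $O(\rho^d)$, then $Q$ and its derivatives are $O(\rho^{2d})$ at points of size $O(\rho)$. By \eqref{est.p} and \eqref{taylor},
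\begin{equation}\label{est.Phi}
|\partial^\beta\Phi_Q|\leq C\rho^{2d-(1-\kappa)|\beta|}\ ,\qquad|Q(m,m',n)-\Phi_Q(m,m')|\leq C\rho^{2d-q}\ ,
\end{equation}
where the second bound holds at every solution in the box.

\subsection{The auxiliary surface}

\begin{lemma}\label{aux}
There is a nonzero $Q\in\Z[u,v,w]$, of degree at most $d$ and height at most $\rho^d$, which vanishes at all the solutions in the box.
\end{lemma}

\begin{proof}
At least $\rho^{d^4/6}=\rho^{2000d^3}$ polynomials of degree at most $d$ have integer coefficients in $[0,\rho^d]$. To each of them associate the numbers
$$
\rho^{9|\beta|/10}\,\partial^\beta\Phi_Q/\beta!\ ,\qquad|\beta|<25d\ ,
$$
computed at the center of the box. There are at most $625d^2$ of these numbers, and each is $O(\rho^{2d})$. Their range is thus covered by at most $(\rho^{3d})^{625d^2}=\rho^{1875d^3}$ cubes of side $\rho^{-1}$.

Two distinct polynomials fall in the same cube; let $Q$ be their difference. By Taylor's formula and \eqref{est.Phi}, on the box
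$$
|\Phi_Q|\leq C\rho^{-1}+C\rho^{2d-\frac9{100}\cdot25d}=o(1)\ .
$$
At a solution, the integer $Q(m,m',n)$ is then $o(1)$, so it vanishes.
\end{proof}

The polynomial of Lemma \ref{aux} has at most $d$ nonconstant irreducible factors over $\Z$, each of height $O(\rho^d)$. From now on $Q$ is one of these factors, $\Phi:=\Phi_Q$, and we consider only the solutions with $Q=0$. If $Q$ does not depend on $w$, they lie over a curve and we are done. So we assume $Q_w\not\equiv0$.

\begin{remark}\label{elim}
Let $G\in\Z[u,v,w]$ have bounded degree and not be divisible by $Q$. The resultant $\operatorname{Res}_w(Q,G)$ is a nonzero polynomial in $(u,v)$ of bounded degree, and it belongs to the ideal $(Q,G)$. Hence the solutions with $G=0$ can be discarded.
\end{remark}

In particular we keep only solutions at which $Q_w\neq0$, that is $|Q_w|\geq1$. Near such a solution the surface $Q=0$ is the graph of an analytic function $Z(u,v)$, with $Z(m,m')=n$.

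\subsection{Points of high contact}\label{sec.flat}

\begin{lemma}\label{contact}
There is an absolute choice of $q$ such that, after discarding $O(\rho^{3/4})$ solutions, all the remaining ones satisfy
\begin{equation}\label{jets}
|\partial^\beta(Z-p)(m,m')|\leq\rho^{-6d-j_0-1}\qquad\forall\,|\beta|\leq j_0\ .
\end{equation}
\end{lemma}

\begin{proof}
Near $(m,m')$ we have $\Phi=(p-Z)K$, where
$$
K:=\int_0^1Q_w(u,v,Z+s(p-Z))\,ds\ .
$$
Since $|p(m,m')-n|\leq3\rho^{-q}$ and $q>2d$, we have $|K(m,m')|\geq1/2$. For $\beta\neq0$, implicit differentiation expresses $\partial^\beta Z$ as a polynomial in the derivatives of $Q$, divided by $Q_w^{2|\beta|-1}$. Hence the derivatives of $Z$, of $K$ and of $1/K$ at $(m,m')$, up to order $j_0$, are bounded by a power of $\rho$ that depends only on $d$ and $j_0$. So there is an absolute integer $r\geq1$, independent of $q$, such that \eqref{jets} holds whenever
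$$
|\partial^\beta\Phi(m,m')|\leq\rho^{-r}\qquad\forall\,|\beta|\leq j_0\ .
$$
Define
$$
r_{j_0}:=r\ ,\qquad r_{j-1}:=2r_j+2d+3\ ,\qquad q:=r_0+2d+1\ .
$$
Then $q>\max\{2d,j_0\}$, and \eqref{est.Phi} gives $|\Phi(m,m')|\leq\rho^{-r_0}$.

Consider a solution where \eqref{jets} fails. There is a smallest $j\in\{1,\dots,j_0\}$ such that some derivative of $\Phi$ of order $j$ exceeds $\rho^{-r_j}$ in modulus at $(m,m')$. So some derivative $\Psi$ of $\Phi$ of order $j-1$ satisfies
$$
|\Psi(m,m')|\leq\rho^{-r_{j-1}}\ ,\qquad|\partial\Psi(m,m')|>\rho^{-r_j}\ ,
$$
with $\partial=\partial_u$ or $\partial_v$. By \eqref{est.Phi}, $|\partial\Psi|\geq\rho^{-r_j}/2$ on the segment in that direction with center $(m,m')$ and half-length $\rho^{-r_j-2d-1}$. On each half of it, $\Psi$ varies monotonically by at least $\rho^{-2r_j-2d-1}/2>\rho^{-r_{j-1}}$. Hence $\Psi$ vanishes within distance $\rho^{-1}$ of $(m,m')$.

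Now $\Psi$ is a nonzero polynomial of bounded degree, taken from a list of bounded length. By Lemma \ref{curves}, there are $O(\rho^{3/4})$ such solutions.
\end{proof}

We have $\partial_u\partial_vZ=G/Q_w^3$, where
$$
G:=-Q_{uv}Q_w^2+Q_{uw}Q_vQ_w+Q_{vw}Q_uQ_w-Q_{ww}Q_uQ_v\in\Z[u,v,w]\ .
$$
Since $\partial_u\partial_vp=0$, at the remaining solutions \eqref{jets} gives $|G|\leq C\rho^{-j_0-1}$. As $G$ takes integer values, it vanishes at all of them. If $Q$ does not divide $G$, Remark \ref{elim} concludes the proof.

\subsection{Graphs of sums, and end of the proof}\label{sec.sum}

Assume finally that $Q$ divides $G$. Let $\mathbb K$ be the field of fractions of $\Q[u,v,w]/(Q)$. It is a finite extension of $\Q(u,v)$, so the derivations $\partial_u,\partial_v$ extend to it. Consider the element $g:=\partial_uw=-Q_u/Q_w$ of $\mathbb K$. Our assumption means that $\partial_vg=0$.

Apply $\partial_v$ to the monic minimal equation of $g$ over $\Q(u,v)$. We get an equation of lower degree, which must be trivial. So the coefficients of the minimal equation belong to $\Q(u)$. Clearing denominators, we obtain an irreducible $F\in\Z[u,z]$ with $\deg_zF\geq1$ and $F(u,g)=0$.

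The resultant $\operatorname{Res}_w(Q,zQ_w+Q_u)\in\Z[u,v,z]$ is nonzero and vanishes at $z=g$. By Gauss's lemma it is divisible by $F$. Hence $F$ has degree at most $2d^2$ and height $O(\rho^{2d^2})$. The relation $F(u,g)=0$ says that $Q$ divides the numerator of $F(u,-Q_u/Q_w)$. Therefore, near each remaining solution,
\begin{equation}\label{Fz}
F(u,\partial_uZ(u,v))=0\ .
\end{equation}

\emph{Case 1: $\deg_zF\geq2$.} The number $\partial_uZ(m,m')=-Q_u/Q_w$ is rational, and it is a root of $F(m,\cdot)$. By Lemma \ref{hit} this happens for $O(\rho^{3/4})$ values of $m$, as required.

\emph{Case 2: $\deg_zF=1$.} We show that, for large $\rho$, no solution remains. Suppose on the contrary that one remains for a sequence of values $\rho\to\infty$, with any admissible $f_1,f_2$ and any box. Write
$$
F(\rho s,z)=c\,(P_0(s)+P_1(s)z)\ ,
$$
with $c>0$ chosen so that the larger of the heights of $P_0,P_1$ is 1. Put $\gamma(s):=\partial_uZ(\rho s,m')$ and $\phi(s):=\sqrt{1-\alpha^2s^2}$. By \eqref{Fz}, $P_0+P_1\gamma=0$ near $s=m/\rho$. For $j<j_0$, the estimates \eqref{jets}, \eqref{taylor} and \eqref{hyp} give
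$$
\gamma^{(j)}(m/\rho)=\rho^jf_1^{(j+1)}(m)+o(1)=\phi^{(j+1)}(m/\rho)+o(1)\ ,
$$
because $\rho^{j}\rho^{-(1-\kappa)(j+1)}\leq\rho^{-1/2}$.

Along a subsequence, $m/\rho$ converges to some $s_*\in\cI_0$, and $P_0,P_1$ converge. The limits, still denoted by $P_0,P_1$, are not both zero, and $P_0+P_1\phi'$ vanishes to order at least $j_0$ at $s_*$. The same is then true of
$$
(P_0+P_1\phi')(P_0-P_1\phi')\phi^2=(1-\alpha^2s^2)P_0^2-\alpha^4s^2P_1^2\ .
$$
This is a polynomial of degree at most $4d^2+2<j_0$, so it is zero. But at $s=1/\alpha$ the first term on the right has odd order and the second has even order, unless $P_0=P_1=0$. This contradiction proves Theorem \ref{arith}. \qed

\section{Proof of the results on the applications}\label{sec.app}

\subsection{Proof of Corollary \ref{field}}

The vector potential $\bA=\big(-\int_0^y\mathsf B(x,y')\,dy',\,0\big)$ is smooth and periodic, and its curl is $\mathsf B$. Since $S$ is simply connected, any other choice gives a unitarily equivalent operator. Apply Theorem \ref{main}. \qed

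\subsection{Proof of Theorem \ref{neumann}}

After the change of gauge of Section \ref{sec.an}, the boundary condition is $\partial_y\psi=0$. In Section \ref{sec.geo} we only have to replace $\sin(\alpha my)$, $m\geq1$, by $\cos(\alpha my)$, $m\geq0$. So it remains to adapt the proof of Theorem \ref{nf}.

Keep $\varphi$ and take $v:=e^{\im\theta^+}b^++e^{\im\theta^-}b^-$. Put $Y^\pm:=D_y+\partial_y\varphi^\pm$. For nonresonant $\xi=(n+k,\alpha m)$, at $y=0,L$ we have
$$
D_yv=e^{\im\theta^+}\big(\xi_2(b^+-b^-)+Y^+b^++Y^-b^-\big)\ .
$$
Let $z_j$ be the function, affine in $y$, that equals $-Y^+b_j^+-Y^-b_j^-$ at $y=0,L$. Replace \eqref{rec} by
\begin{gather*}
g_j:=\cL b_j-\sum_{i<j}e_ib_{j-i}-\big(2\im(t\partial_x+\partial_y)z_j,\,0\big)\ ,\qquad e_j:=\langle g_j\rangle\ ,\\
b_{j+1}:=(z_j,0)+\frac1{2\im}\cS(g_j-e_jb_0)\ .
\end{gather*}
Since $z_j$ has size $\rho^{14\ep j+5\ep}$, the bounds on sizes and degrees are unchanged. So is the cancellation in the interior. At the boundary $b^+_{j+1}-b^-_{j+1}=z_j$, and therefore $D_yv=O(\rho^{-J(1-14\ep)+5\ep})$ there.

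Subtract from $v$ the function, quadratic in $y$ and zero at $y=0$, that has the same $y$-derivative as $v$ at $y=0,L$. The boundary condition now holds exactly. The residual changes by $O(\rho^{2-J(1-14\ep)+5\ep})$, which is $O(\rho^{-J/2})$ because $J\geq10$. The rest of the proof is the same. \qed

\appendix

\section{Two lemmas on plane curves}

We keep the hypotheses and the terminology of Section \ref{sec.ar}.

\begin{lemma}\label{curves}
Let $\Gamma\subset\R^2$ be the zero set of a nonzero real polynomial of bounded degree. There are $O(\rho^{3/4})$ solutions with $\dist((m,m'),\Gamma)\leq\rho^{-1}$, uniformly in the coefficients of the polynomial.
\end{lemma}

\begin{proof}
By B\'ezout's theorem, the part of $\Gamma$ in a square of side $O(\rho)$ is the union of a bounded number of points, segments and monotone convex arcs. Each has length $O(\rho)$ and total curvature at most $\pi/2$. Cut them into $O(\rho^{3/4})$ pieces of length at most $\rho^{1/4}$ and total curvature at most $\rho^{-3/4}$.

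The $\rho^{-1}$-neighborhood of a piece lies in a rectangle with sides $O(\rho^{1/4})$ and $O(\rho^{-1/2})$. Its area is $o(1)$, so its integer points are collinear. We show that at most two of them come from solutions.

Suppose that three do. Write them as $(m_0,m_0')+s_i(l,l')$, with all the symbols integers and $s_1<s_2<s_3$, and let $n_i$ be their third coordinates. The function $h(s):=f_1(m_0+ls)+f_2(m_0'+l's)$ satisfies $-h''\simeq(l^2+l'^2)/\rho$ by \eqref{hyp}. For some $s\in[s_1,s_3]$, the integer $(s_3-s_2)n_1-(s_3-s_1)n_2+(s_2-s_1)n_3$ equals
$$
\tfrac12(s_2-s_1)(s_3-s_2)(s_3-s_1)\,h''(s)+O(\rho^{1/4-q})\ .
$$
Since $(s_3-s_1)\sqrt{l^2+l'^2}=O(\rho^{1/4})$, the modulus of this number lies between $c\rho^{-1}$ and $C\rho^{-1/4}$. This is impossible for an integer.
\end{proof}

\begin{lemma}\label{hit}
Let $F\in\Z[u,z]$ be irreducible, of bounded degree, with $\deg_zF\geq2$ and height at most a fixed power of $\rho$. Then $F(m,\cdot)$ has a rational root for $O(\rho^{3/4})$ integers $m$ with $|m|\leq C\rho$.
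\end{lemma}

\begin{proof}
We use the following consequence of \cite[Theorem 15]{HB}. Let $P\in\Z[u,y]$ be absolutely irreducible, of bounded degree and of height $\mathsf H$. Let $B_1,B_2\geq2$, and let $T$ be the maximum of $B_1^iB_2^j$ over the monomials $u^iy^j$ that occur in $P$. Then, for every $\varsigma>0$, the number of integer zeros of $P$ with $|u|\leq B_1$ and $|y|\leq B_2$ is at most
$$
C_\varsigma\,(B_1B_2\mathsf H)^\varsigma\exp\Big(\frac{\log B_1\log B_2}{\log T}\Big)\ .
$$

Let $b(u)z^\ell$ be the leading term of $F$ in $z$, and put $P(u,y):=b(u)^{\ell-1}F(u,y/b(u))$. This integer polynomial is monic in $y$ and irreducible over $\Q$. Discard the boundedly many zeros of $b$. If $F(m,z)=0$ with $z\in\Q$, then $y=b(m)z$ is a root of $P(m,\cdot)$. Hence $y$ is an integer, bounded by a fixed power $B_2$ of $\rho$.

If $P$ is absolutely irreducible, take $B_1=C\rho$. Then $T\geq B_2^2$, and the bound above is $O(\rho^{3/4})$ for small $\varsigma$. Otherwise every rational zero of $P$ lies on two distinct conjugate components of the curve $P=0$, and B\'ezout's theorem bounds the number of such zeros by a constant.
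\end{proof}

\end{document}
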